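\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hyphens]{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}

\begin{document}

\title[Quartic twists in every weight]{Selmer ranks and central values of the quartic twists $y^2=x^3-Dx$, uniformly in the weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

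\subjclass[2020]{Primary 11G40, 11G05; Secondary 11F67, 11G15, 11R45}
\keywords{Complex multiplication, quartic twists, Selmer groups, Hecke $L$-values, Birch and Swinnerton-Dyer conjecture}

\begin{abstract}
Let $\psi_D$ be the Hecke character of $E_D\colon y^2=x^3-Dx$. We prove that, for every $k\ge0$, the $2$-adic Bloch--Kato Selmer group of $\psi_D^{2k+1}$ at the centre has dimension at most one for all but $O(X/(\log X)^{1/700})$ of the fourth-power-free $D$ with $|D|\le X$. The implied constant does not depend on $k$. Outside a set of the same size, the central value $L(\psi_D^{2k+1},k+1)$ is non-zero exactly when the root number is $+1$. For $k=0$ this saves a power of $\log X$ in the number of curves of rank at least two and, with recent converse theorems, in the number of curves for which the $p$-adic and complex Birch and Swinnerton-Dyer quotients are not known to agree. We do not prove that they agree for any curve of rank two. The proof combines Fox derivatives, box norms and a random choice of lifts of Frobenius elements to a free pro-$2$ group.
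\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $\cD(X)$ be the set of fourth-power-free integers $D$ with $0<|D|\le X$, and let $\psi_D$ be the Hecke character of $K=\Q(i)$ attached to $E_D\colon y^2=x^3-Dx$. Calonge Fabregat \cite{CF} compares two normalised leading terms of $E_D$. The complex quotient $q_\infty$ is the leading coefficient of $L(E_D,s)$ divided by the period and the regulator, and $q_p$ is its analogue at a prime $p\equiv1\pmod4$ of good reduction. They are equal in analytic rank at most one, and he conjectures that they are equal in rank two. His main tool is the sequence of central values $L(\psi_D^{2k+1},k+1)$, which the Katz measure interpolates. In the example he follows through this sequence, the order of vanishing is as small as the sign allows for each $k>0$ in the range computed.

Two questions are left behind. For how many $D$ does the equality $q_p=q_\infty$ lie beyond the theorems in rank zero and one? And how often does one of the central values vanish without being forced to by the sign? Goldfeld's conjecture \cite{Goldfeld}, transposed to this family, predicts that both events are rare. Smith's theorems on quadratic twists \cite{Smith17,Smith22,Smith25} do not apply, because a class of quadratic twists contains only $O(X^{1/2})$ elements of $\cD(X)$.

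We give one bound that answers both questions, saves a power of $\log X$, and is uniform in $k$. The conjecture in rank two remains open.

\subsection{Results}
Let $V_{D,k}$ be the self-dual $2$-adic representation of the newform of weight $2k+2$ whose $L$-function is $L(\psi_D^{2k+1},s)$. Let $w(D,k)$ be its root number and
\[r(D,k)=\dim_{\Q_2}H^1_f(\Q,V_{D,k}).\]
Thus $r(D,0)$ is the corank of the $2^\infty$-Selmer group of $E_D$. All implied constants in this paper are absolute.

\emph{Selmer ranks.}

\begin{introtheorem}[Theorem~\ref{thm:main}]\label{thm:A}
For all $k\ge0$ and $X\ge3$,
\[\#\{D\in\cD(X): r(D,k)\ge2\}\ll\frac{X}{(\log X)^{1/700}}.\]
In particular this bounds the number of $D\in\cD(X)$ with $\operatorname{rank}E_D(\Q)\ge2$.
\end{introtheorem}

No relation between $k$ and $X$ is imposed.

\emph{Central values.} To pass from Selmer groups to $L$-values one needs the parity of $r(D,k)$. For $k>0$ we obtain it, for almost all $D$, from the proof of Theorem~\ref{thm:A} and a deformation to $k=0$.

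\begin{introtheorem}[\S\ref{ss:proofB}]\label{thm:B}
Let $k\ge0$. For all but $O(X/(\log X)^{1/700})$ elements $D\in\cD(X)$:
\begin{enumerate}
\item if $w(D,k)=+1$, then $L(\psi_D^{2k+1},k+1)\ne0$ and $r(D,k)=0$;
\item if $w(D,k)=-1$, then $r(D,k)=1$.
\end{enumerate}
Each case occurs for a proportion $\frac12+O((\log X)^{-1/700})$ of $\cD(X)$. For all but $O(X/(\log X)^{1/1400})$ elements of $\cD(X)$, assertions \textup{(1)} and \textup{(2)} hold simultaneously for all $k\le(\log X)^{1/1400}$.
\end{introtheorem}

\emph{The Birch and Swinnerton-Dyer quotients.} In the next statement, and nowhere else, we use two recent preprints \cite{OAI1,OAI2}. They are needed for the curves of root number $-1$.

\begin{introtheorem}[\S\ref{ss:proofC}]\label{thm:C}
For all but $O(X/(\log X)^{1/700})$ elements $D\in\cD(X)$, the curve $E_D$ satisfies the full Birch and Swinnerton-Dyer conjecture, and $q_p=q_\infty\in\Q$ for every prime $p\equiv1\pmod4$ of good reduction. The average rank of $E_D(\Q)$ over $\cD(X)$ is $\frac12+O((\log X)^{-1/1000})$.
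\end{introtheorem}

\subsection{The method}
The cohomology of $V_{D,k}$ lies in the kernel of a matrix of Fox derivatives. Let the large prime factors of $D$ vary, and expand the matrix in powers of $\lambda=1+i$. The digit of $\lambda^m$ contains a term that depends on $m+2$ of the primes, whereas the earlier digits are sums of terms that depend on at most $m+1$. If the new term has small box norm, it is independent of all earlier digits. A kernel that is too large then survives every second digit with probability at most $\frac12$, and we can use a number of digits proportional to $\log\log X$.

The matrix depends on lifts of Frobenius elements to a free pro-$2$ group, and the cohomology does not. We choose the lifts at random. The expected box norm is then made of terms that either vanish or are sums of a non-trivial quadratic Hecke character over primes. We never have to decide which case occurs. The weight does not enter the new term, which explains the uniformity in $k$.

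\subsection{Relation to previous work}
The strategy of varying a few prime factors in a grid, and of controlling one level of the Selmer group at a time by the Frobenius of a large prime, is due to Smith \cite{Smith17,Smith22}. He constructs governing fields and selects subgrids by Ramsey-type arguments, with error terms of the shape $\exp(-c\sqrt{\log\log\log X})$. The random lifts and the box norm replace these two steps. For the curves $E_D$, the Selmer group of the $2$-isogeny was studied by Kane and Thorne \cite{KT}; for cubic twists, the $3$-Selmer group was studied by Koymans and Smith \cite{KS}. Section~\ref{sec:first} is a weak form of the moment method of Heath-Brown \cite{HB}. We know of no earlier saving of a power of $\log X$ for this family, in any weight.

Presentations of pro-$2$ Galois groups by inertia generators go back to Koch \cite{Koch}. The terms that we isolate are sums of Milnor invariants of primes, as in Morishita \cite{Morishita}. The box norm inequality is that of Babai, Nisan and Szegedy \cite{BNS} and Gowers \cite{Gowers}. The deformation in \S\ref{ss:deform} is a simple case of the ideas of Mazur and Rubin \cite{MR} and Nekov\'a\v{r} \cite{Nekovar} on parity. Theorem~\ref{thm:B} uses the converse theorem of Burungale and Tian \cite{BT}.

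\subsection{Organisation}
Section~\ref{sec:setting} introduces the representations and divides $\cD(X)$ into boxes. Section~\ref{sec:first} treats the first digit. Section~\ref{sec:fox} defines the matrix, and Section~\ref{sec:box} estimates the box norm. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:B} and~\ref{thm:C} in Section~\ref{sec:values}. Section~\ref{sec:final} lists what is left open.

\section{Setting}\label{sec:setting}

\subsection{The representations}
Let $\cO=\Z_2[i]$ and $\lambda=1+i$. For $D\in\Q^\times$, the $2$-adic Tate module $T_D$ of $E_D$ is free of rank one over $\cO$, with a semilinear action of $G_\Q$, and
\[V_{D,k}=\bigl(T_D^{\otimes_\cO(2k+1)}\bigr)(-k)\otimes\Q .\]
This representation has dimension two over $\Q_2$ and cyclotomic determinant, and it depends only on $D$ modulo fourth powers. Let $S_D$ consist of $\infty$, $2$ and the odd primes $p$ with $4\nmid v_p(D)$, and put
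\[h(D,k)=\dim H^1(G_{S_D},V_{D,k}).\]

\begin{lemma}\label{lem:coh}
Write $V=V_{D,k}$.
\begin{enumerate}
\item $H^1(\Q_v,V)=0$ for $v\in S_D\setminus\{2\}$, and $H^0(\Q_v,V)=H^2(\Q_v,V)=0$ for all finite $v\in S_D$.
\item $H^1(\Q_2,V)$ is a plane with a non-degenerate symmetric pairing. It has exactly two isotropic lines, one of which is $H^1_f(\Q_2,V)$.
\item The image $\Lambda_{D,k}$ of $H^1(G_{S_D},V)$ in this plane is an isotropic line, and $\dim H^2(G_{S_D},V)=h(D,k)-1$.
\end{enumerate}
In particular $r(D,k)\le h(D,k)$. If $h(D,k)=1$, then $r(D,k)$ is $1$ or $0$ according as $\Lambda_{D,k}$ is or is not $H^1_f(\Q_2,V)$.
\end{lemma}
\begin{proof}
At an odd $p\in S_D$ inertia acts through a non-trivial subgroup of $\mu_4\subset\cO^\times$. The group $G_{\Q_2(i)}$ acts by a non-trivial $\cO^\times$-valued character, since the Hodge--Tate weights are $k+1$ and $-k$. So the local $H^0$ vanish at the finite places of $S_D$. The determinant gives an alternating self-duality $V\simeq V^*(1)$. Now (1) and (2) follow from local duality, the local Euler characteristic formula, and the fact that $H^1_f$ is its own annihilator \cite[Prop.~3.8]{BK}. Part (3) follows from Poitou--Tate duality and the global Euler characteristic formula.
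\end{proof}

Our main result is the following. The exponent $\varepsilon=-1$ is needed in \S\ref{ss:proofB}.

\begin{theorem}\label{thm:main}
Uniformly for $k\ge0$ and $\varepsilon=\pm1$,
\[\#\{D\in\cD(X):h(D^\varepsilon,k)\ge2\}\ll X/(\log X)^{1/700}.\]
\end{theorem}

Until the end of Section~\ref{sec:proof}, we fix $k$ and $\varepsilon$ and assume that $X$ exceeds a large absolute constant.

\subsection{The filtration}
For $d\in\Q^\times$ let $\chi_d\colon G_\Q\to\F_2$ be the additive character of $\Q(\sqrt d)$. By the description of quartic twists, we may identify every $V_{D^\varepsilon,k}$ with $V=\Q_2(i)$, in such a way that $g\in G_\Q$ acts by
\[\rho_D(g)=\kappa_D(g)\rho_1(g),\qquad \kappa_D(g)=\bigl(g(D^{1/4})/D^{1/4}\bigr)^{\pm1}\in\mu_4 .\]
The sign depends only on $k$ and $\varepsilon$. We fix fourth roots of $-1$ and of the primes, and form $D^{1/4}$ by multiplying them; then $\kappa_{Dp}=\kappa_D\kappa_p$. The representation $\rho_1$ is unramified at the odd primes, and each $\rho_1(g)$ has the form $x\mapsto\alpha x$ or $x\mapsto\alpha\bar x$ with $\alpha\in\cO^\times$.

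Let $\cF^m$ be the module of $\Q_2$-linear endomorphisms of $V$ that map $\lambda^a\cO$ into $\lambda^{a+m}\cO$ for every $a\in\Z$. The group $\cF^0/\cF^m$ has order $4^m$. Every $\rho_D(g)$ lies in $1+\cF^1$, so the image of $\rho_D$ is a pro-$2$ group. We identify each $\lambda^a\cO/\lambda^{a+1}\cO$ with $\F_2$, and note that
\begin{equation}\label{eq:kappa}
\kappa_D(g)\equiv1+\chi_D(g)\lambda\pmod{\lambda^2}.
\end{equation}

The map $\lambda^{a-1}\cO/\lambda^{a}\cO\to\lambda^{a}\cO/\lambda^{a+1}\cO$ induced by $\rho_D(g)-1$ is additive in $g$. For $D=1$ it is therefore a quadratic character unramified at the odd primes. Increasing $a$ by one changes it by $\chi_{-1}$, because $\bar\lambda/\lambda=1-\lambda$. By \eqref{eq:kappa}, it is
\begin{equation}\label{eq:Da}
\chi_{D_a}(g),\qquad\text{where } D_a=(-1)^auD
\end{equation}
and $u\in\{\pm1,\pm2\}$ does not depend on $D$ or $a$.

\subsection{Boxes}
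Put
\[\cL=\log X,\qquad \ell=\log\log X,\qquad z=\exp(\ell^3),\qquad M=\lfloor\ell/50\rfloor .\]
Then $2^M\le\cL^{1/70}$. Divide $(z,\infty)$ into consecutive intervals $(y,y(1+1/\cL)]$, and call the set of primes in such an interval a \emph{block}. By the prime number theorem, a block with $y\le X$ has $\gg y/\cL^2$ elements, and at most $3/5$ of them are $\equiv1\pmod4$.

A \emph{box} is a set of integers
\[\{D^\flat p_1\cdots p_s: p_j\in I_j\},\]
where $I_1<\dots<I_s$ are distinct blocks and $D^\flat$ is a fourth-power-free integer, of either sign, with no prime factor greater than $z$. Distinct boxes are disjoint. Let $t$ be the number of odd primes dividing $D^\flat$, and put
\[A=\{j:I_j\subset[e^{\cL^{1/10}},e^{\cL^{1/5}}]\},\qquad B=\{j:I_j\subset[e^{\cL^{1/2}},\infty)\}.\]
A box is \emph{typical} if it meets $\cD(X)$ and
\begin{equation}\label{eq:typical}
s\le2\ell,\qquad t\le\ell/1000,\qquad |A|\ge\ell/12,\qquad |B|\ge\ell/4 .
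\end{equation}
A typical box is contained in $\cD(2X)$.

\begin{lemma}\label{lem:boxes}
All but $O(X\cL^{-1/700})$ elements of $\cD(X)$ lie in a typical box.
\end{lemma}
\begin{proof}
An element that lies in no box is divisible by $pp'$, with $p$ and $p'$ in one block. The number of these is $\ll X\sum_I(\sum_{p\in I}1/p)^2\ll X\ell/\cL$.

For a set $\mathcal P$ of primes up to $X$, let $\omega_{\mathcal P}(n)$ count the prime factors of $n$ in $\mathcal P$, and let $\Sigma=\sum_{p\in\mathcal P}1/p$. For fixed $y>0$ one has $\sum_{n\le X}y^{\omega_{\mathcal P}(n)}\ll Xe^{(y-1)\Sigma}$ \cite[Thm.~01]{HT}. For the primes counted by $A$ we have $\Sigma=\ell/10+O(1)$. Taking $y=5/6$ shows that $|A|<\ell/12$ for $O(X\cL^{-\delta})$ integers, where
\[\delta=\tfrac1{10}\bigl(\tfrac16+\tfrac56\log\tfrac56\bigr)>\tfrac1{700}.\]
For $s$, $t$ and $|B|$ the sums $\Sigma$ are at most $\ell+O(1)$, equal to $O(\log\ell)$, and equal to $\ell/2+O(1)$. The choices $y=2$, $y=e^{10}$ and $y=1/2$ give smaller bounds.
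\end{proof}

From now on we fix a typical box, and $\Prob$ and $\Ex$ refer to the uniform measure on it. The primes $p_1,\dots,p_s$ are independent.

\section{The first descent}\label{sec:first}

For $D$ in the box, let $W_D$ consist of $-1$, $2$ and the odd primes dividing $D$. It has $n=s+t+2$ elements and is a basis of a subgroup $\Gamma_D\subset\Q^\times/\Q^{\times2}$. Labelling $p_j$ by $j$, we identify every $\Gamma_D$ with the same space $\F_2^n$. For $d\in\Gamma_D$ let $d^\sharp=(d_1,\dots,d_s)$ be its coordinates at $p_1,\dots,p_s$, and let $\one=(1,\dots,1)\in\F_2^s$. Put
\[\cS_a(D)=\{d\in\Gamma_D:\ d\in\{1,D_a\}\text{ in }\Q_{p_j}^\times/\Q_{p_j}^{\times2}\text{ for }1\le j\le s\}.\]
This group depends on $a$ modulo $2$. With the Legendre symbol $[\,\cdot\,/\,\cdot\,]$ written additively, a given vector $d$ lies in $\cS_a(D)$ if and only if
\begin{equation}\label{eq:system}
\sum_{l\ne j}(d_l+d_j)\,[p_l/p_j]=f_j(p_j)\qquad(1\le j\le s),
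\end{equation}
where the functions $f_j\colon I_j\to\F_2$ depend only on $d$, $a$ and the box. By quadratic reciprocity, once the classes of the $p_j$ modulo $4$ are fixed, this is an affine system in the unknowns $[p_l/p_j]$, $l<j$. Its linear part does not depend on these classes.

\begin{lemma}\label{lem:linear}
Suppose that a collection of equations \eqref{eq:system} has linear part of rank at least $r$, and let $I_j'\subset I_j$. The probability that the equations hold and that $p_j\in I_j'$ for all $j$ is at most $2^{-r}\prod_j(|I_j'|/|I_j|)+z^{-1/7}$.
\end{lemma}
\begin{proof}
Keep $r$ independent equations, fix the classes modulo $4$ in one of the $2^s$ ways, and detect the equations with characters of $\F_2^r$. The trivial character gives the main term. Any other character involves some $[p_l/p_j]$. Fix the remaining primes and apply the bound
\[\sum_{a\le Y}\sum_{b\le Y'}\alpha_a\beta_b\Bigl(\frac ab\Bigr)\ll YY'\min(Y,Y')^{-1/6}(\log3YY')^{7/6},\]
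valid for coefficients of modulus at most one supported on odd squarefree integers \cite[Lemma~2]{FI}. The total error is $2^s\cL^{O(1)}z^{-1/6}\le z^{-1/7}$.
\end{proof}

Call a pair $(d,e)\in\F_2^n\times\F_2^n$ \emph{independent} if $\one,d^\sharp,e^\sharp$ are linearly independent.

\begin{proposition}\label{prop:pairs}
If $(d,e)$ is independent, then for all $a$ and $a'$
\[\Prob\bigl(d\in\cS_a(D),\ e\in\cS_{a'}(D)\bigr)\ll4^{-s}.\]
\end{proposition}
\begin{proof}
Put $w_j=(d_j,e_j)\in\F_2^2$. A linear relation among the $2s$ left-hand sides is a family of linear forms $\xi_j$ on $\F_2^2$ such that $(\xi_l+\xi_j)(w_l+w_j)=0$ for all $l\ne j$. By independence the $w_j$ do not lie on an affine line, so there are three indices at which they are distinct. For any $j$, two of these indices $l$ have $w_l\ne w_j$, and the two vectors $w_l+w_j$ form a basis of $\F_2^2$. Thus all the $\xi_j$ are determined by three of them, and the rank is at least $2s-6$. Now apply Lemma~\ref{lem:linear}.
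\end{proof}

Call $D$ \emph{regular} if $d\mapsto d^\sharp$ is injective on $\cS_0(D)$ and on $\cS_1(D)$, and the two images have no common vector other than $0$ and $\one$.

\begin{proposition}\label{prop:regular}
$\Prob(D\text{ is not regular})\ll2^t(4/5)^{|B|}$.
\end{proposition}
\begin{proof}
Let $\Gamma^\flat=\{d:d^\sharp=0\}$, a group of order $2^{t+2}$. We exclude three events.

(a) \emph{Some $d\in\Gamma^\flat\setminus\{\pm1\}$ is a square modulo every $p_j\equiv1\pmod4$.} The indicator function of the primes $p\equiv1\pmod4$ with $(d/p)=-1$ is
\[\tfrac14\Bigl(1+\Bigl(\frac{-1}p\Bigr)-\Bigl(\frac dp\Bigr)-\Bigl(\frac{-d}p\Bigr)\Bigr).\]
The last two characters are non-principal, of conductor at most $\exp(\ell^5)$. In the prime number theorem for a real character \cite[Ch.~20]{Davenport}, an exceptional zero contributes negatively to the sum over an interval. Hence these primes make up at least $1/5$ of $I_j$ for each $j\in B$, and (a) has probability at most $2^{t+2}(4/5)^{|B|}$.

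(b) \emph{All the $p_j$ are $\equiv1\pmod4$.} This has probability at most $(3/5)^s$.

(c) \emph{Some $d\in\cS_0(D)$ has $d^\sharp$ non-constant, and $p_j\equiv1\pmod4$ throughout one of the two level sets of $d^\sharp$.} For such $d$ the system \eqref{eq:system} has rank $s-1$, since the complete bipartite graph on the two level sets is connected. By Lemma~\ref{lem:linear}, the probability is
\[\ll2^{t-s}\sum_{U\subset\{1,\dots,s\}}(3/5)^{|U|}+2^{n}z^{-1/7}\ll2^t(4/5)^s.\]

Outside (a) and (b), no non-trivial element of $\Gamma^\flat$ is a square modulo all the $p_j$. This gives the injectivity. Suppose that $d\in\cS_0(D)$ and $e\in\cS_1(D)$ have the same non-constant image. Then $de\in\Gamma^\flat$ equals $(-1)^{d_j}$ in $\Q_{p_j}^\times/\Q_{p_j}^{\times2}$ for every $j$. Outside (a) this forces $de=\pm1$, and either sign implies (c).
\end{proof}

\section{The matrix of Fox derivatives}\label{sec:fox}

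\subsection{Markings}
Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ that is unramified at the primes greater than $2X$. Let $W$ consist of $-1$ and the primes up to $2X$. The $\chi_w$, $w\in W$, form a basis of $\operatorname{Hom}(G,\F_2)$. Choose dual elements $g_w\in G$ such that, for each odd prime $p\in W$, the element $g_p$ generates an inertia group at $p$. They generate $G$. Let $F$ be the free pro-$2$ group on the symbols $g_w$, and let $N$ be the kernel of $F\to G$. We regard $\chi_d$, $\kappa_D$ and $\rho_D$ as functions on $F$.

The Fox derivatives $\partial_w\colon F\to\Z_2[[F]]$ are the continuous maps with
\[\partial_w(gh)=\partial_wg+g\,\partial_wh,\qquad\partial_wg_{w'}=\delta_{ww'};\]
see \cite{Morishita}. We write $\langle f,\alpha\rangle$ for the integral of a continuous function $f$ on $F$ against $\alpha\in\Z_2[[F]]$. A continuous cocycle $c$ of $F$ with values in $(V,\rho_D)$ satisfies
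\begin{equation}\label{eq:fox}
c(h)=\sum_{w\in W}\langle\rho_D,\partial_wh\rangle\,c(g_w).
\end{equation}
If $\tau=\gamma g_{w'}\gamma^{-1}$ and $w\ne w'$, then $\partial_w\tau=(1-\tau)\partial_w\gamma$. Therefore
\begin{equation}\label{eq:conj}
\langle f,\partial_w\tau\rangle=0\qquad\text{if }f(\tau g)=f(g)\text{ for all }g\in F.
\end{equation}

For a place $v$, the maximal pro-$2$ quotient of $G_{\Q_v}$ has $n_v$ generators, where $n_\infty=1$, $n_2=3$, and $n_p=2$ for $p$ odd. A \emph{marking} consists, for $v=\infty$ and for each prime $v\le2X$, of a place above $v$ and of lifts $h_{v,1},\dots,h_{v,n_v}\in F$ of the images in $G$ of such a system of generators. For $p$ odd we require that $\tau_p=h_{p,1}$ come from a generator of inertia and be conjugate to $g_p$ in $F$, and that $\sigma_p=h_{p,2}$ come from a Frobenius element. Evaluation on the generators identifies $\Q_v^\times/\Q_v^{\times2}=H^1(\Q_v,\F_2)$ with $\F_2^{n_v}$.

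\subsection{The matrix}
Fix a marking. For $D$ in the box put
\[P=V^{W_D},\qquad Q=\bigoplus_{v\in S_D}V^{n_v},\qquad \Psi_D=\bigl(\langle\rho_D,\partial_wh_{v,i}\rangle\bigr)_{(v,i),\,w}\colon P\to Q.\]
The entries lie in $\cF^0$. As before we label $p_j$ by $j$, so that $P$ and $Q$ do not depend on $D$. Their dimensions over $\Q_2$ are $2n$ and $4n$. Let $P^a$ and $Q^a$ be the lattices of vectors with coordinates in $\lambda^a\cO$.

The augmentation of $\partial_wh$ is $\chi_w(h)$ modulo $2$. So $\Psi_D$ induces on $P^a/P^{a+1}\to Q^a/Q^{a+1}$ the localisation map
\begin{equation}\label{eq:loc}
\Gamma_D\longrightarrow\bigoplus_{v\in S_D}\Q_v^\times/\Q_v^{\times2}.
\end{equation}
This map is injective, from dimension $n$ to dimension $2n$. By Hilbert reciprocity, its image is its own annihilator under the sum of the Hilbert symbols $(\ ,\ )_v$, written additively.

For $v\ne2$ let
\[Z_v=\bigl\{\bigl((\rho_D(h_{v,i})-1)x\bigr)_i:x\in V\bigr\}\subset V^{n_v}.\]
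Let $Z_2\subset V^3$ be the space of values, on the local generators, of the cocycles of $G_{\Q_2}$ whose class lies in $\Lambda_{D^\varepsilon,k}$. The dimensions are $1$ at $\infty$, $3$ at $2$, and $2$ at the odd primes. Hence $Z_D=\bigoplus_vZ_v$ has dimension $2n$.

At $v=p_j$ we have $\rho_D(\tau_v)=\pm i$, and so
\begin{equation}\label{eq:Zp}
Z_v\cap Q^a=\bigl\{\bigl((\rho_D(\tau_v)-1)x,\ (\rho_D(\sigma_v)-1)x\bigr):x\in\lambda^{a-1}\cO\bigr\}.
\end{equation}
By \eqref{eq:Da}, the image of this lattice in $\Q_v^\times/\Q_v^{\times2}$ is $\{1,D_a\}$.

\subsection{Leading terms}
The \emph{level} of a non-zero $c\in P$ is the largest $a$ with $c\in P^a$. Its \emph{leading term} is its image in $P^a/P^{a+1}=\Gamma_D$. The level of a non-zero linear form $y\colon Q\to\Q_2$ is the largest $b$ with $y(Q^b)\not\subset\Z_2$. Its leading term is the induced map
\[\bar y\colon Q^b/Q^{b+1}\to\tfrac12\Z_2/\Z_2=\F_2.\]
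In both cases, multiplication by a power of $2$ changes the level by an even number and does not change the leading term. For a subspace of dimension $r$, the leading terms of a given level form, together with $0$, a vector space over $\F_2$. The dimensions for the levels $0$ and $1$ add up to $r$, because $\lambda^2\cO=2\cO$.

\begin{proposition}\label{prop:leading}
Let $D$ be regular and $h(D^\varepsilon,k)\ge2$. There are $a,b\in\{0,1\}$ and an independent pair $(d,e)\in\cS_a(D)\times\cS_{b+1}(D)$ with the following properties:
\begin{enumerate}
\item some $c\in P$ with $\Psi_Dc\in Z_D$ has level $a$ and leading term $d$;
\item some linear form $y$ vanishing on $Z_D+\Psi_DP$ has level $b$ and leading term $\sum_v(e,\cdot)_v$.
\end{enumerate}
\end{proposition}
\begin{proof}
A continuous cocycle of $G_{S_D}$ with values in $V$ factors through a pro-$2$ quotient, and so gives a cocycle of $F$ that vanishes on the $g_w$ with $w\notin W_D$. By \eqref{eq:fox} it is determined by the vector $c\in P$ of its remaining values, and $\Psi_Dc\in Z_D$ by Lemma~\ref{lem:coh}. These cocycles form a space of dimension $2+h(D^\varepsilon,k)\ge4$. The spaces $P$ and $Q/Z_D$ have the same dimension. So both the kernel and the cokernel of $P\to Q/Z_D$ have dimension at least $4$.

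By \eqref{eq:loc} and \eqref{eq:Zp}, a vector of level $a$ in the kernel has its leading term in $\cS_a(D)$. Let $y$ be a form of level $b$ vanishing on $Z_D+\Psi_DP$. Then $\bar y$ kills the image of \eqref{eq:loc}, so $\bar y=\sum_v(e,\cdot)_v$ for a unique $e\in\Gamma_D$. It also kills the class of $D_b$ at each $p_j$, whose annihilator is $\{1,-D_b\}$. Hence $e\in\cS_{b+1}(D)$.

Since $D$ is regular, the vectors $d^\sharp$ obtained from the kernel at levels $0$ and $1$ span a space of dimension at least $4-1=3$. The same holds for the vectors $e^\sharp$. Choose $e$ with $e^\sharp\notin\langle\one\rangle$, and then $d$ with $d^\sharp\notin\langle\one,e^\sharp\rangle$.
\end{proof}

\section{Random markings and the box norm}\label{sec:box}

Let $\Theta$ be a real function on a product of $r$ finite sets. Its box norm is defined by
\[\|\Theta\|^{2^r}=\Ex_{x^0,x^1}\prod_{\omega\in\{0,1\}^r}\Theta(x_1^{\omega_1},\dots,x_r^{\omega_r}).\]
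Call a complex function a \emph{cylinder product} if it has the form $f_1\cdots f_r$, where $|f_i|\le1$ and $f_i$ does not depend on the $i$-th variable. Applying the Cauchy--Schwarz inequality once in each variable gives \cite{BNS,Gowers}
\begin{equation}\label{eq:gcs}
|\Ex(\Theta f)|\le\|\Theta\|\qquad\text{for every cylinder product }f.
\end{equation}

A \emph{test} consists of a subset $J\subset A$ with $|J|=m+1$ and $1\le m\le M$, an index $j_*\in B$, a non-constant vector $(d_j)\in\F_2^J$, and a vector $(\epsilon_j)\in\F_2^J$. For $p_j\in I_j$ $(j\in J)$ and $h\in F$ put
\begin{equation}\label{eq:mu}
\mu(h)=\sum_{j\in J}d_j\Bigl\langle\prod_{l\in J\setminus\{j\}}\chi_{p_l},\ \partial_{p_j}h\Bigr\rangle\in\F_2 .
\end{equation}
Given a marking, the test defines a function on $\prod_{j\in J}I_j\times I_{j_*}$:
\[\Theta\bigl((p_j),q\bigr)=\begin{cases}(-1)^{\mu(\sigma_q)}&\text{if }\chi_{p_j}(\sigma_q)=\epsilon_j\text{ for all }j\in J,\\0&\text{otherwise.}\end{cases}\]

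\begin{proposition}\label{prop:marking}
There is a marking such that $\|\Theta\|\le\exp(-\cL^{1/20})$ for every test.
\end{proposition}
\begin{proof}
Start from any marking. Independently for each $q\in\bigcup_{j\in B}I_j$, choose $\gamma\in F$ and $\delta\in N$ according to Haar measure, and replace $(\tau_q,\sigma_q)$ by
\[(\gamma\tau_q\gamma^{-1},\ \delta\gamma\sigma_q\gamma^{-1}).\]
The result is again a marking. We show that, for each test, the expected value of $\|\Theta\|^{2^{m+2}}$ is at most $\exp(-\frac12\cL^{1/10})$. There are at most $s5^s\le\cL^4$ tests, and $2^{m+2}\le4\cL^{1/70}$, so this suffices.

\emph{The product over a cube.} A cube is a choice of $p_j,p_j'\in I_j$ for each $j\in J$. Put $\chi_j=\chi_{p_jp_j'}$ and $H=\bigcap_j\ker\chi_j\subset F$; note that $N\subset H$. The sum of \eqref{eq:mu} over the $2^{m+1}$ vertices of the cube is
\[\nu(h)=\sum_{j\in J}d_j\Bigl\langle\prod_{l\ne j}\chi_l,\ \partial_{p_j}h+\partial_{p_j'}h\Bigr\rangle .\]
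The product of $\Theta(\,\cdot\,,q)$ over the vertices is $\Pi(\sigma_q)$, where $\Pi$ vanishes outside $H$ and, on $H$,
\begin{equation}\label{eq:Pi}
\Pi=2^{-m-1}\sum_{U\subset J}(-1)^{\sum_{j\in U}\epsilon_j}\,\eta_U,\qquad\eta_U=(-1)^{\nu+\sum_{j\in U}\chi_{p_j}}.
\end{equation}
By definition, $\|\Theta\|^{2^{m+2}}$ is the average over the cubes of $(\Ex_q\Pi(\sigma_q))^2$, with $q$ uniform in $I_{j_*}$. Let $\bar\Pi(q)$ be the expected value of $\Pi(\sigma_q)$ for the random marking. By independence, the expected value of $(\Ex_q\Pi(\sigma_q))^2$ is at most
\begin{equation}\label{eq:variance}
\bigl(\Ex_q\bar\Pi(q)\bigr)^2+1/|I_{j_*}| .
\end{equation}

\emph{The $\eta_U$ are non-trivial characters.} Assume $p_j\ne p_j'$ for all $j$. The integrands in $\nu$ are invariant under $H$, so the product rule shows that $\nu$ is a homomorphism on $H$. Number $J$ as $\{0,\dots,m\}$ so that $d_0\ne d_1$, write $x_j=g_{p_j}$, and let
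\[\zeta=[x_m,[x_{m-1},\dots[x_1,x_0]\dots]]\in H.\]
The $x_j$ form the basis of $F/H$ dual to the $\chi_j$. In $\F_2[F/H]$ one has
\[\partial_w[g,h]=(1+h)\,\partial_wg+(1+g)\,\partial_wh .\]
It follows that the image of $\partial_{p_j}\zeta$ in this ring is $\prod_{l\ne j}(1+x_l)$ for $j=0,1$, and that all the other derivatives of $\zeta$ have image $0$. Hence $\nu(\zeta)=d_0+d_1=1$. The $\chi_{p_j}$ vanish on commutators, so $\eta_U(\zeta)=-1$ for every $U$.

\emph{The two cases.} If $\nu$ is non-trivial on $N$, then averaging over $\delta$ gives $\bar\Pi(q)=0$ for every $q$.

Otherwise each $\eta_U$ is a non-trivial character of $H/N\subset G$. It cuts out a quadratic extension $\cK'$ of $\cK=\Q(\sqrt{p_jp_j'}:j\in J)$. By \eqref{eq:conj}, it is trivial on the conjugates of $g_p$ for every odd prime $p$ outside the cube. So $\cK'/\Q$ is unramified at these primes, and the usual bound for the different gives
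\[[\cK':\Q]=2^{m+2},\qquad\log|\mathrm{disc}\,\cK'|\le2^{m+2}\bigl(\log2^{m+3}+2(m+1)\cL^{1/5}\bigr)\le\cL^{0.22}.\]
Extend $\eta_U$ by zero outside $H$. Its average over the conjugates of $\sigma_q$ is $[\cK:\Q]^{-1}\sum\eta_U(\mathfrak q)$, the sum being over the primes $\mathfrak q$ of $\cK$ of norm $q$.

\emph{The sum over primes.} We apply the effective Chebotarev theorem \cite[Thm.~1.3]{LO} to $\cK'/\cK$. If $\log y\ge10[\cK':\Q](\log|\mathrm{disc}\,\cK'|)^2$, it gives
\[\sum_{\mathrm N\mathfrak q\le y}\eta_U(\mathfrak q)\ll y^{\beta_0}+y\exp\Bigl(-c\sqrt{\log y/[\cK':\Q]}\Bigr),\]
where $c>0$ is absolute and $\beta_0$ is the exceptional real zero of the zeta function of $\cK'$, if there is one. The condition holds for $\log y\ge\cL^{1/2}$. Primes of degree greater than one contribute $O(2^m\sqrt y)$. By \eqref{eq:Pi}, it follows that
\begin{equation}\label{eq:small}
|\Ex_q\bar\Pi(q)|\le\exp(-\cL^{1/5}),
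\end{equation}
unless $\beta_0>1-\cL^{-1/4}$ for some $U$.

\emph{Exceptional zeros.} Stark \cite[Lemma~10]{Stark} shows that, for a field obtained from $\Q$ by a tower of normal extensions, a real zero of the zeta function in $[1-1/(16\log|\mathrm{disc}|),1)$ is a zero for a quadratic subfield. So a zero $\beta_0>1-\cL^{-1/4}$ belongs to a real primitive Dirichlet character of conductor at most $\exp(\cL^{0.22})$, ramified only at $2$ and at primes of the cube. By the theorem of Landau and Page \cite[Ch.~14]{Davenport}, at most one real primitive character of conductor up to $\exp(\cL^{0.22})$ has such a zero. Since $X$ is large, its conductor is not a power of $2$. Fix an odd prime factor $p_*$ of it.

Thus \eqref{eq:small} holds for every cube that has $p_j\ne p_j'$ for all $j$ and does not contain $p_*$. The other cubes have proportion at most $3(m+1)/\min_{j\in A}|I_j|\le\cL^3\exp(-\cL^{1/10})$. With \eqref{eq:variance}, this gives the required bound.
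\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Fix a marking as in Proposition~\ref{prop:marking}.

\subsection{Cells and patterns}
For $1\le m\le M+1$, we say that two elements $D$ of the box lie in the same \emph{$m$-cell} if they have the same values of:
\begin{enumerate}
\item[(i)] the entries of $\Psi_D$ modulo $\cF^m$;
\item[(ii)] $\kappa_{p_j}(h_{v,i})$, for every $j$ and every row $(v,i)$;
\item[(iii)] $\rho_{D^\flat}(h_{v,i})$ modulo $\cF^{M+2}$, for every row $(v,i)$.
\end{enumerate}
There are $\exp(O(\ell^3))$ cells, and each $(m+1)$-cell lies in an $m$-cell. By \eqref{eq:loc}, the groups $\cS_a(D)$ are constant on a $1$-cell.

The space $Z_2$ takes at most $128$ values on the box, since it is determined by the three values $\kappa_D(h_{2,i})$ and the choice of one of two isotropic lines. A \emph{pattern} $\theta$ consists of an independent pair $(d,e)$, of $a,b\in\{0,1\}$, and of a value of $Z_2$. There are $O(4^{s+t})$ patterns. Let $\cB_\theta$ be the set of $D$ in the box that have this value of $Z_2$ and satisfy the conclusion of Proposition~\ref{prop:leading} with these $a,b,d,e$. Let $\cU_m$ be the union of the $m$-cells that meet $\cB_\theta$. Then $\cB_\theta\subset\cU_{M+1}\subset\dots\subset\cU_1$, and by Proposition~\ref{prop:pairs}
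\begin{equation}\label{eq:U1}
\Prob(\cU_1)\ll4^{-s}.
\end{equation}

Put $A_e=\{j\in A:e_j=0\}$. The pattern is \emph{generic} if $|A_e|\ge|A|/4$, the vector $d^\sharp$ is not constant on $A_e$, and $e_j=1$ for some $j\in B$.

\begin{proposition}\label{prop:half}
Let $\theta$ be generic, $1\le m\le M$ and $m\equiv b-a\pmod2$. Then
\[\Prob(\cU_{m+1})\le\tfrac12\Prob(\cU_m)+\exp(-\cL^{1/25}).\]
\end{proposition}
\begin{proof}
Let $C$ be an $m$-cell that meets $\cB_\theta$, and choose $D'\in C\cap\cB_\theta$. Take the form $y$ of Proposition~\ref{prop:leading}(2) for $D'$, and multiply it by a power of $2$ so that its level is $a+m$. Let $c_d\in P^a$ have coordinate $\lambda^a$ on the support of $d$ and $0$ elsewhere. For $D\in C$ the entries of $\Psi_D-\Psi_{D'}$ lie in $\cF^m$, so we may define
\[\beta(D)=\bar y\bigl((\Psi_D-\Psi_{D'})c_d\bigr)\in\F_2 .\]
This function is constant on $(m+1)$-cells.

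\emph{$\beta$ vanishes on $C\cap\cB_\theta$.} Let $D\in C\cap\cB_\theta$, and let $c$ be as in Proposition~\ref{prop:leading}(1) for $D$. The spaces $Z_v$ for $D$ and $D'$ agree at $2$, by the definition of a pattern. They agree at $\infty$ and at the odd primes dividing $D^\flat$, by (ii). At the $p_j$, the lattices \eqref{eq:Zp} agree modulo $Q^{a+M+1}$, by (ii) and (iii). Hence
\[\Psi_Dc\in Z_D\cap Q^a\subset Z_{D'}+Q^{a+M+1},\]
and $y(\Psi_Dc)\in\Z_2$. Also $y(\Psi_{D'}c)=0$. Since $c\equiv c_d\pmod{P^{a+1}}$, we get $\beta(D)=0$.

\emph{$\beta$ is equidistributed on $C$.} We claim that
\begin{equation}\label{eq:balanced}
\bigl|\Ex\bigl(1_C\,(-1)^\beta\bigr)\bigr|\le\exp(-\cL^{1/20}).
\end{equation}
We have $|A_e|\ge\ell/48\ge M+1$. Choose $J\subset A_e$ with $m+1$ elements on which $d^\sharp$ is not constant, and $j_*\in B$ with $e_{j_*}=1$. Fix the primes whose index is not in $J_*=J\cup\{j_*\}$. It is enough to prove \eqref{eq:balanced} for the average over the $m+2$ remaining primes, which we call free. Write $q=p_{j_*}$.

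Recall that $\bar y=\sum_v(e,\cdot)_v$ with $e\in\cS_{b+1}(D')$, and view $\bar y$ as a sum of coordinates indexed by rows. For $j\in J$ the element $e$ is a local square at the $j$-th prime of $D'$, so no row with index $j$ occurs in $\bar y$. At the index $j_*$ it has odd valuation and pairs non-trivially with the unramified class, so the row of $\sigma_q$ does occur.

Let $\rho'$ be the representation attached to the product of $D^\flat$ and the fixed primes. Expanding $\rho_D=\prod_{j\in J_*}\kappa_{p_j}\cdot\rho'$, we write the entry of $\Psi_D$ in row $(v,i)$ and column $w$ as
\begin{equation}\label{eq:expand}
\sum_{U\subset J_*}\Bigl\langle\prod_{j\in U}(\kappa_{p_j}-1)\cdot\rho',\ \partial_wh_{v,i}\Bigr\rangle .
\end{equation}
The term indexed by $U$ lies in $\cF^{|U|}$. It depends only on $v$, $w$ and the $p_j$ with $j\in U$.

Modulo $\cF^m$ only the terms with $|U|\le m-1$ remain, and each of them omits at least one free prime. Each quantity in (ii) and (iii) depends on at most two primes, and $2<m+2$. Detecting the conditions (i) with characters of $\cF^0/\cF^m$, we see that $1_C$ is an average of cylinder products.

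Now choose a complex character $\xi$ of $\lambda^a\cO/\lambda^{a+m+1}\cO$ with $\xi(\lambda^{a+m})=-1$. On $C$, the function $(-1)^\beta$ is a constant of modulus one times the product of the values $\xi(\alpha\lambda^a)$. Here $\alpha$ runs over the entries of $\Psi_D$ whose row occurs in $\bar y$ and whose column is in the support of $d$. Insert \eqref{eq:expand}; only the terms with $|U|\le m$ contribute. No row has its index in $J$. So a term can involve all $m+2$ free primes only if
\[v=q,\qquad w=p_j\text{ with }j\in J,\qquad U=J\setminus\{j\}.\]
By \eqref{eq:kappa}, these terms contribute $(-1)^{\mu(\sigma_q)}$, with $\mu$ as in \eqref{eq:mu}, and also $(-1)^{\mu(\tau_q)}$ if the row of $\tau_q$ occurs. But $\mu(\tau_q)=0$ by \eqref{eq:conj}. All the other terms together contribute a cylinder product.

Finally, by (ii), the $\chi_{p_j}(\sigma_q)$ have constant values $\epsilon_j$ on $C$. Therefore $1_C(-1)^\beta$ is an average of functions $\Theta f$, where $\Theta$ belongs to the test $(J,j_*,(d_j),(\epsilon_j))$ and $f$ is a cylinder product. Now \eqref{eq:balanced} follows from \eqref{eq:gcs} and Proposition~\ref{prop:marking}.

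By the first step, $\beta$ vanishes on $C\cap\cU_{m+1}$. By \eqref{eq:balanced}, this set has probability at most $\frac12\Prob(C)+\exp(-\cL^{1/20})$. It remains to sum over the $\exp(O(\ell^3))$ cells $C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
At least $\lfloor M/2\rfloor$ values of $m$ have the parity required in Proposition~\ref{prop:half}. With \eqref{eq:U1}, this gives
\[\Prob(\cB_\theta)\ll2^{-M/2}4^{-s}\]
for a generic pattern. For the other patterns we use $\Prob(\cB_\theta)\ll4^{-s}$. By Hoeffding's inequality and a direct count, the proportion of pairs $(d,e)\in\F_2^n\times\F_2^n$ that fail one of the three conditions of genericity is at most
\[\exp(-|A|/8)+2(3/4)^{|A|}+2^{-|B|}.\]
By Proposition~\ref{prop:leading}, an element $D$ with $h(D^\varepsilon,k)\ge2$ either is not regular or lies in some $\cB_\theta$. Using Proposition~\ref{prop:regular} and \eqref{eq:typical}, we obtain
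\[\Prob\bigl(h(D^\varepsilon,k)\ge2\bigr)\ll4^t\bigl(2^{-M/2}+\exp(-|A|/8)+(4/5)^{|B|}\bigr)\ll\cL^{-1/200}.\]
The event on the left does not depend on the marking, and no constant depends on $k$ or $\varepsilon$. The typical boxes are disjoint subsets of $\cD(2X)$, so Lemma~\ref{lem:boxes} completes the proof. \qed

\medskip
Theorem~\ref{thm:A} follows, since $r(D,k)\le h(D,k)$ and $\operatorname{rank}E_D(\Q)\le r(D,0)$.

\section{Central values and the Birch and Swinnerton-Dyer quotient}\label{sec:values}

\subsection{Deformation to weight two}\label{ss:deform}
We also write $\psi_D\colon G_K\to\cO^\times$ for the character of $T_D$. All the points of $E_1[\lambda^3]$ are defined over $K$, so $\psi_1$ takes values in the torsion-free group $1+\lambda^3\cO$. Hence $\phi=\psi_1/\bar\psi_1$ is an anticyclotomic character, unramified outside $2$, with image isomorphic to $\Z_2$. The group $G_K$ acts on $V_{D,k}$ by
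\begin{equation}\label{eq:family}
\psi_D^{k+1}\bar\psi_D^{-k}=\psi_{D^*}\,\phi^k,\qquad D^*=D^{2k+1}.
\end{equation}
Fix $k$, and call $D$ \emph{good} if $h(D,k)=h(D^*,0)=1$. Modulo fourth powers, $D^*$ is $D^\varepsilon$ with $\varepsilon=(-1)^k$. So by Theorem~\ref{thm:main}, all but $O(X\cL^{-1/700})$ elements of $\cD(X)$ are good.

\begin{lemma}\label{lem:deform}
Let $D$ and $D'$ be good, with $D/D'\in\Q_2^{\times4}$. Then $r(D,k)=r(D',k)$ if and only if $r(D^*,0)=r(D'^*,0)$.
\end{lemma}
\begin{proof}
Let $\mathcal R=\cO[[\operatorname{im}\phi]][1/2]$, a principal ideal domain, and let $\Phi\colon G_K\to\mathcal R^\times$ be the tautological character. Put $\mathcal V=\operatorname{Ind}_K^\Q(\psi_{D^*}\Phi)$, and define $\mathcal V'$ likewise. Since $\Phi$ is trivial on the image of the transfer, both have cyclotomic determinant. Their restrictions to $G_{\Q_2}$ are isomorphic, and we identify them. Cup product gives a symmetric pairing on $\mathcal H=H^1(\Q_2,\mathcal V)$. As in Lemma~\ref{lem:coh}, the local $H^1$ vanishes at $\infty$ and at the odd ramified primes. By global reciprocity, the images of $H^1(G_{S_D},\mathcal V)$ and $H^1(G_{S_{D'}},\mathcal V')$ in $\mathcal H$ are therefore isotropic.

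Let $\mathfrak m$ be one of the two maximal ideals of $\mathcal R$ at which $\Phi$ becomes $1$ or $\phi^k$. By \eqref{eq:family}, $\mathcal V/\mathfrak m$ is $V_{D^*,0}$ or $V_{D,k}$, with scalars extended to $\Q_2(i)$, and similarly for $\mathcal V'$. By Lemma~\ref{lem:coh} and goodness, these specialisations have $H^0=H^2=0$, both globally and at $2$. So the three groups $H^1$ are free over $\mathcal R_{\mathfrak m}$ and commute with specialisation. Thus $\mathcal H_{\mathfrak m}$ is a plane with a perfect pairing. The two global images are isotropic direct summands of rank one, whose reductions are the lines $\Lambda$ of Lemma~\ref{lem:coh}.

Since $2$ is invertible, such a plane has exactly two isotropic summands of rank one, and their reductions are distinct. So the two lines $\Lambda$ at $\mathfrak m$ coincide if and only if the two global images span the same line over the fraction field of $\mathcal R$. This condition does not depend on $\mathfrak m$. By Lemma~\ref{lem:coh}, the two lines $\Lambda$ coincide if and only if the two Selmer ranks are equal.
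\end{proof}

\subsection{Root numbers}
The local root number of $V_{D,k}$ at $\infty$ depends only on $k$. At $2$ it depends only on $k$ and the class of $D$ in $\Q_2^\times/\Q_2^{\times4}$. At an odd prime $p$ it is that of $E_{D^*}$, by \eqref{eq:family}: the character $\phi$ is locally trivial if $p$ is inert, and the root number depends only on the action of inertia if $p$ splits. By \cite[Prop.~2]{Rohrlich} it equals $(-2/p)$ if $v_p(D)$ is odd, and $(-1/p)$ if $v_p(D)\equiv2\pmod4$. In particular
\begin{equation}\label{eq:ratio}
w(D,k)\,w(D',k)=w(D^*,0)\,w(D'^*,0)\qquad\text{if }D/D'\in\Q_2^{\times4}.
\end{equation}

\begin{lemma}\label{lem:signs}
Uniformly in $k$, $\sum_{D\in\cD(X)}w(D,k)\ll X^{2/3}$. In each class of $\Q_2^\times/\Q_2^{\times4}$, each sign occurs for a set of fourth-power-free $D$ of positive density.
\end{lemma}
\begin{proof}
Write $D=D_1D_2$, where $D_1>0$ is the product of $2^{v_2(D)}$ and the odd prime powers $p^{v_p(D)}$ with $v_p(D)\ge2$. Fix $D_1$ and the class of $D_2$ modulo $16$. This fixes the class of $D$ in $\Q_2^\times/\Q_2^{\times4}$, and every class arises in this way. Then $w(D,k)$ is a constant times $(-2/|D_2|)$, which is a constant times the sign of $D_2$. The numbers of positive and of negative squarefree $D_2$ in the given class, prime to $D_1$ and with $|D_2|\le X/D_1$, have the same positive main term, with error $O(2^{\omega(D_1)}(X/D_1)^{1/2})$. The sum of the errors over $D_1$ is $O(X^{2/3})$.
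\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{ss:proofB}
We use two known results. The first is the $2$-parity theorem of Monsky \cite{Monsky}: $(-1)^{r(D,0)}=w(D,0)$. The second is the converse theorem of Burungale and Tian \cite{BT}: if a newform of even weight has complex multiplication and its Bloch--Kato Selmer group at the centre vanishes, for any one prime, then its central value is non-zero.

Let $D$ be good. By Lemma~\ref{lem:signs} and Theorem~\ref{thm:main}, there is a good $D'$ with $D/D'\in\Q_2^{\times4}$ and $w(D',k)=-w(D,k)$. By \eqref{eq:ratio} and the $2$-parity theorem, $r(D^*,0)\ne r(D'^*,0)$. By Lemma~\ref{lem:deform},
\[\{r(D,k),\,r(D',k)\}=\{0,1\}.\]
The twist of Selmer rank $0$ has non-zero central value, so it is the one with root number $+1$. This proves (1) and (2) for every good $D$. The proportions follow from Lemma~\ref{lem:signs}, and the last assertion follows by summing over $k$. \qed

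\subsection{Proof of Theorem~\ref{thm:C}}\label{ss:proofC}
Let $k=0$ and let $D$ be good. If $w(D,0)=+1$, then $L(E_D,1)\ne0$, and the full Birch and Swinnerton-Dyer formula for such a CM curve is a theorem of Burungale and Flach \cite{BF}. If $w(D,0)=-1$, then $r(D,0)=1$. For an elliptic curve over $\Q$ whose $p^\infty$-Selmer group has corank at most one for some $p$, the preprint \cite{OAI1} shows that the analytic and algebraic ranks equal that corank and that the Tate--Shafarevich group is finite, and \cite{OAI2} proves the full formula.

The equality $q_p=q_\infty\in\Q$ is the interpolation formula in rank zero. In rank one it is the theorem of Perrin-Riou \cite{PR} and Rubin \cite[Thm.~8.2]{Rubin}, with the normalisations of \cite{CF}; the $p$-adic height of a generator is non-zero by Bertrand \cite{Bertrand}.

Descent by the $2$-isogeny gives $\operatorname{rank}E_D(\Q)\le2\omega(2D)$, and $\sum_{|D|\le X}\omega(2D)^4\ll X\ell^4$. By H\"older's inequality, the $D$ that are not good contribute $O(\ell\,\cL^{-3/2800})$ to the average rank. With Lemma~\ref{lem:signs} this gives the last assertion. \qed

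\section{Concluding remarks}\label{sec:final}

\subsection{What is proved and what is not}
Theorems~\ref{thm:A} and~\ref{thm:B} are unconditional and hold in every weight. Theorem~\ref{thm:C} confines any failure of $q_p=q_\infty$ in the family to $O(X/(\log X)^{1/700})$ curves. The curves of rank two, which are the subject of the conjecture of \cite{CF}, all belong to this exceptional set. We prove nothing about $q_p$ or about the Tate--Shafarevich group of any one of them.

\subsection{Limitations}
(1) The exponent $1/700$ has not been optimised. The method gains a bounded factor for each prime divisor of $D$, so it says nothing about prime $D$ and cannot reach a bound below $X/\log X$.
(2) For $k>0$ and root number $-1$ we determine the Selmer rank, but not the order of vanishing of the complex $L$-function.

\subsection{Questions}
\begin{enumerate}
\item Is it true, for almost all $D$, that $L(\psi_D^{2k+1},k+1)\ne0$ for \emph{every} $k$ of root number $+1$? Theorem~\ref{thm:B} gives this for the $k$ in any prescribed set of $(\log X)^{1/1400}$ weights.
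\item Does a form of Proposition~\ref{prop:half} hold in a thin family with a rational point, such as $D=a^2+b^4$? It could show that the Selmer corank is exactly two for almost all members of root number $+1$. The obstacle is that such a family is not a union of boxes.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.

\bibitem{Bertrand} D. Bertrand, \emph{Propri\'et\'es arithm\'etiques de fonctions th\^eta \`a plusieurs variables}, Number theory, Noordwijkerhout 1983, Lecture Notes in Math. 1068, Springer, 1984.

\bibitem{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem{BF} A. Burungale and M. Flach, \emph{The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication}, Camb. J. Math. \textbf{12} (2024).

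\bibitem{BT} A. Burungale and Y. Tian, \emph{A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin}, Ann. of Math. (2) \textbf{203} (2026).

\bibitem{CF} M. Calonge Fabregat, \emph{Elliptic units, derived Heegner classes and the $p$-adic Birch and Swinnerton-Dyer quotient of CM elliptic curves of rank two}, arXiv:2611.09192.

\bibitem{Davenport} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Ternary quadratic forms with rational zeros}, J. Th\'eor. Nombres Bordeaux \textbf{22} (2010), 97--113.

\bibitem{Goldfeld} D. Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, Number theory, Carbondale 1979, Lecture Notes in Math. 751, Springer, 1979, 108--118.

\bibitem{Gowers} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. (2) \textbf{166} (2007), 897--946.

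\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem}, Invent. Math. \textbf{111} (1993), 171--195.

\bibitem{KT} D. Kane and J. Thorne, \emph{On the $\phi$-Selmer groups of the elliptic curves $y^2=x^3-Dx$}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017), 71--93.

\bibitem{Koch} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem{KS} P. Koymans and A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, arXiv:2405.09311.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, Algebraic number fields (Durham, 1975), Academic Press, 1977, 409--464.

\bibitem{MR} B. Mazur and K. Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann. of Math. (2) \textbf{166} (2007), 579--612.

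\bibitem{Monsky} P. Monsky, \emph{Generalizing the Birch--Stephens theorem. I. Modular curves}, Math. Z. \textbf{221} (1996), 415--420.

\bibitem{Morishita} M. Morishita, \emph{Knots and primes}, Springer, 2012.

\bibitem{Nekovar} J. Nekov\'a\v{r}, \emph{On the parity of ranks of Selmer groups. III}, Doc. Math. \textbf{12} (2007), 243--274.

\bibitem{OAI1} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. \textbf{89} (1987), 455--510.

\bibitem{Rohrlich} D. Rohrlich, \emph{Variation of the root number in families of elliptic curves}, Compositio Math. \textbf{87} (1993), 119--151.

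\bibitem{Rubin} K. Rubin, \emph{$p$-adic $L$-functions and rational points on elliptic curves with complex multiplication}, Invent. Math. \textbf{107} (1992), 323--350.

\bibitem{Smith17} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Smith22} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674, arXiv:2207.05143.

\bibitem{Smith25} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem{Stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\end{thebibliography}

\end{document}
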